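\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\vol}{vol}

\begin{document}

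\title{Simultaneous prime values of binary cubic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{11N32 (11B30, 11D57, 11N36)}

\begin{abstract}
We prove the Bateman--Horn conjecture for any number of irreducible binary cubic forms evaluated at pairwise transversal linear maps, for which four variables suffice. An application is given to the Hasse principle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Bateman--Horn conjecture predicts how often several irreducible polynomials take prime values at the same time. We shall be concerned with polynomials built from irreducible binary cubic forms $F_1,\dots,F_t\in\ZZ[x,y]$. Let us call a system of linear maps $\psi_1,\dots,\psi_t:\ZZ^d\to\ZZ^2$ \emph{transversal} if each $\psi_j$ has rank $2$ and each pair $(\psi_i,\psi_j)$ with $i\neq j$ has rank $4$. The sum to be estimated is
$$
T(N)=\sum_{n\in\ZZ^d\cap\cR}\ \prod_{j=1}^t\Lambda\big(F_j(\psi_jn+a_j)\big),
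$$
where $\cR\subseteq[-N,N]^d$ is convex, $a_j\in\ZZ^2$, and the von Mangoldt function is extended to $\ZZ$ by $\Lambda(-n)=\Lambda(n)$ and $\Lambda(0)=0$.

A binary cubic form takes only $O(Y^{2/3})$ values up to $Y$, so that even the case $t=1$ is difficult. Heath-Brown \cite{HB} showed that $x^3+2y^3$ represents the expected number of primes, and Heath-Brown and Moroz \cite{HBM1,HBM2} extended this to all irreducible binary cubic forms. When $t=2$ transversality separates the variables. The first new case is $t=3$ and $d=4$.

Much more is known for polynomials whose values are not sparse. Linear systems of finite complexity were settled by Green, Tao and Ziegler \cite{GT1,GT3,GTZ}. Kai \cite{Kai} carried their theorem over to number fields, thereby treating systems of complete norm forms. In degree $3$ these are ternary forms, and at least six variables are needed. Green and Sawhney \cite{GS} handled $x$, $y$ and $x^2+ny^2$, and Achenjang and Woo \cite{AW} have recently allowed any number of linear forms alongside one definite binary quadratic form. We prove the corresponding result for binary cubic forms, with no restriction on $t$, in \S\ref{s:T}.

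\begin{thm}\label{t:main}
Let $F_1,\dots,F_t$ be irreducible binary cubic forms, let $\psi_1,\dots,\psi_t$ be transversal and let $C\geq1$. Then
$$
T(N)=\vol(\cR)\prod_p\sigma_p+o(N^d)
$$
as $N\to\infty$, uniformly in $\cR$ and in $|a_j|\leq CN$, where
$$
\sigma_p=\Big(1-\frac1p\Big)^{-t}p^{-d}\,\#\Big\{n\in\FF_p^d:\prod_jF_j(\psi_jn+a_j)\neq0\Big\}.
$$
The product converges, and vanishes only if one of its factors does.
\end{thm}

Take $F=x^3+2y^3$, for example. For every $k\geq2$ there is a constant $c_k>0$ such that the number of $u,v\in\ZZ^2\cap[1,N]^2$ for which
$$
F(u),\ F(u+v),\ \dots,\ F(u+(k-1)v)
$$
are all prime is asymptotic to $c_kN^4(\log N)^{-k}$. The maps $u$, $v$ and $-u-v$ give an analogue of Vinogradov's theorem: every sufficiently large vector in $\ZZ^2$ with odd first coordinate is a sum of three vectors at which $|F|$ is prime. Our argument depends on transversality, and it says nothing about prime values of $x^3+2y^3$ with $y$ prime.

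Theorem \ref{t:main} will be derived from an estimate for a single form. Let $L=\log X$ and $z_0=\exp(\sqrt L)$. Call an integer \emph{$y$-rough} if it has no prime factor below $y$, and put
$$
\Lambda^\sharp(n)=\prod_{p<z_0}\Big(1-\frac1p\Big)^{-1}1_{n\text{ is $z_0$-rough}}.
$$
We use the language of \cite{GT2} for nilmanifolds $G/\Gamma$. In particular $G$ is connected, simply connected and filtered. The next result occupies \S\ref{s:special} and \S\ref{s:general}.

\begin{thm}\label{t:nil}
Let $F$ be an irreducible binary cubic form with no fixed prime divisor. Fix $W\geq 1$ and a nilmanifold $G/\Gamma$. Then
$$
\sum_{v\in P}(\Lambda-\Lambda^\sharp)(F(v))\,\Phi(g(v)\Gamma)=o(X^2)
$$
as $X\to\infty$. This is uniform in polynomial sequences $g:\ZZ^2\to G$, in functions $\Phi$ of bounded Lipschitz norm, and in sets $P$ obtained by intersecting a residue class modulo $W$ with a rectangle in $[-X,X]^2$.
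\end{thm}

The proof involves bilinear sums over vectors $\alpha,\beta\in\ZZ^3$ with $\alpha\cdot\beta=0$. As in \cite{HB}, we express $\alpha$ as a vector product. Writing $\alpha=\beta_1\times\beta_2$ and $\beta=i\beta_1+j\beta_2$ turns the sparse sum into an average over a full box. After one use of Cauchy's inequality there are two commuting shifts of $(\beta_1,\beta_2)$, each of which moves just one of the unknown coefficients. Shifts of a similar kind appear in \cite{GS}. They let us remove the coefficients throughout Heath-Brown's Type II range, leaving a polynomial orbit on $(G/\Gamma)^8$. The reduction to equidistributed orbits, and the passage from Theorem \ref{t:nil} to Theorem \ref{t:main}, follow the strategy of Green and Tao \cite{GT1,GT3}.

Simultaneous prime values can be used to produce rational points, by an argument that goes back to Hasse and is developed in \cite{HSW}. We record one such consequence, to be proved in \S\ref{s:norm}.

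\begin{thm}\label{t:hasse}
Let $F_j$ and $\psi_j$ be as in Theorem \ref{t:main}, and let $E_1,\dots,E_t$ be cyclic extensions of $\QQ$. Then the system
$$
F_j(\psi_ju)=\Nm_{E_j/\QQ}(z_j)\neq0\qquad(1\leq j\leq t)
$$
in $u\in\QQ^d$ and $z_j\in E_j$ satisfies the Hasse principle.
\end{thm}

We write $|\cdot|$ for the sup norm, $\|\cdot\|$ for the distance to the nearest integer, $\EE$ for an average and $e(x)$ for $e^{2\pi ix}$. Rectangles and cubes have sides parallel to the axes. Implied constants may depend on the forms and linear maps.

\section{Theorem \ref{t:nil}: special case}\label{s:special}

We first take $\Phi$ to be constant, but ask for more uniformity in $P$. A \emph{cell} is the set $P$ of non-zero $v\in\ZZ^2\cap\Omega$ with $v\equiv v_0\pmod q$, where $\Omega\subseteq[-X,X]^2$ is a rectangle and $q\leq L^D$. Here $D$ is any fixed constant. We write $\cN$ for a quantity that is $O(X^2L^{-k})$ for every fixed $k$.

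Let $\theta$ be a root of $F(x,1)$, let $K=\QQ(\theta)$ and let $\fj$ be the fractional ideal $(1,\theta)$. Since $F$ is primitive, for non-zero $v=(x,y)\in\ZZ^2$ the ideal
$$
\fn(v)=(x-\theta y)\fj^{-1}
$$
is integral and has norm $|F(v)|$. An ideal is $y$-rough if its norm is. Let $\varpi_p<1$ be the proportion of $v\in\FF_p^2$ with $F(v)=0$. Then $\varpi_p=n_p/p+O(p^{-2})$, where $n_p$ is the number of prime ideals of norm $p$. Put
$$
V_P(y)=1_{\gcd(F(v_0),q)=1}\frac{\vol(\Omega)}{q^2}\prod_{\substack{p<y\\p\nmid q}}(1-\varpi_p),\qquad
U(P)=V_P(z_0)\prod_{p<z_0}\Big(1-\frac1p\Big)^{-1}.
$$
The object of this section is the estimate
\begin{equation}\label{eq:special}
\sum_{v\in P}(\Lambda-\Lambda^\sharp)(F(v))=o(U(P))+\cN,
\end{equation}
uniformly in the cell $P$. We prove it from scratch, since the steps will be needed again in \S\ref{s:general}.

The condition $\fa\mid\fn(v)$ defines a lattice $\mathsf L(\fa)\subseteq\ZZ^2$, whose index we denote by $\rho(\fa)^{-1}$. We treat the remainders in the following lemma by Daniel's method \cite{Dan}.

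\begin{lem}\label{l:sieve}
Let $z_0\leq y\leq E\leq X^{1/100}$ and $Q\leq X^2$. For $y$-rough $\fa$ we have
$$
\#\{v\in P:\fa\mid\fn(v),\ \fn(v)\text{ is $y$-rough}\}
=\rho(\fa)V_P(y)\big(1+O(e^{-\log E/\log y})\big)+r(\fa),
$$
where $\sum_{\Nm\fa\leq Q}|r(\fa)|\ll_\ve E^3X^{1+\ve}Q^{1/2}$. The same holds if the roughness condition is replaced by the upper bound sieve of level $E$ from the fundamental lemma.
\end{lem}

\begin{proof}
Apply the fundamental lemma \cite[Chapter 6]{FI}. For $e\leq E$ composed of primes below $y$, the $v\equiv v_0\pmod q$ in $\mathsf L(\fa)$ with $e\mid F(v)$ fill at most $e^2$ cosets of $qe\,\mathsf L(\fa)$. The number of points of each coset in $\Omega$ is the expected volume plus $O(X/|v_\fa|)$, where $v_\fa$ is a shortest non-zero vector of $\mathsf L(\fa)$. Now $|v_\fa|\ll Q^{1/2}$, and each vector arises from $O(X^\ve)$ ideals because $\fa\mid\fn(v_\fa)$. Hence $\sum_\fa|v_\fa|^{-1}\ll X^\ve Q^{1/2}$.
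\end{proof}

Fix a small $\tau>0$, then a much smaller $\eta>0$, and put $z=X^\tau$. The word \emph{rough} on its own will mean $z$-rough. Lemma \ref{l:sieve} and the prime ideal theorem give
\begin{equation}\label{eq:U}
\sum_{v\in P}\Lambda^\sharp(F(v))=U(P)+\cN,\qquad
V_P(z)=(e^{-\gamma}+o(1))\frac{U(P)}{\tau L}.
\end{equation}
For sums over rough ideals of norm at most $X^2$, and any $Z,\delta\geq1$, we have
\begin{equation}\label{eq:mertens}
\sum\rho(\fa)\ll\tau^{-3},\qquad
\sum\Big|\rho(\fa)-\frac1{\Nm\fa}\Big|\ll_\tau\frac1z,\qquad
\sum_{Z<\Nm\fa\leq Ze^\delta}\frac1{\Nm\fa}\ll_\tau\frac\delta L.
\end{equation}
Indeed $\rho$ is multiplicative on ideals with coprime norms, and $\rho(\fp)=1/p$ if $\Nm\fp=p$. Suppose that $\Nm\fa=p^k$, with $k\geq2$ and $p$ large. Then $\rho(\fa)\leq p^{-2}$ since $F$ is separable modulo $p$, and $\rho(\fa)\ll p^{-2k/3}$ since $p^k\mid F(v_\fa)\neq0$. These ideals therefore contribute $O(p^{-2})$ to the Euler factor at $p$, and \eqref{eq:mertens} follows from Mertens' estimates.

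We now decompose $\Lambda$. Let $\Lambda_K$ and $\mu$ be the usual functions on ideals, and let the subscripts $\leq$ and $>$ restrict a function to norms at most $X$ and exceeding $X$. Vaughan's identity, combined with $\mu*\Lambda_K=-\mu\log\Nm$, shows that for $\Nm\fn>X$ we have
$$
\Lambda_K(\fn)=\log\Nm\fn\sum_{\substack{\fd\mid\fn\\ \Nm\fd\leq X}}\mu(\fd)-(f_1*1)(\fn)+(f_2*f_3)(\fn),
$$
where $f_1=(\mu_\leq*\Lambda_{K,\leq})_>$, $f_2=\Lambda_{K,>}$ and $f_3=\mu_>*1$. We use this for rough $\fn$ only. Such ideals have $O_\tau(1)$ divisors when $\Nm\fn\ll X^3$. Put
$$
I=[X^{1+\eta},X^{3/2-\eta}],\qquad J=[X^{3/2+\eta/2},X^{2-\eta/2}],
$$
and suppose that $X^3/z_0\leq\Nm\fn\ll X^3$. In either convolution both factors have norm at least $X/z_0$. If one has norm in $I$ then the other has norm in $J$. Otherwise $\fn$ has a divisor with norm in
\begin{equation}\label{eq:window}
[X/z_0,X^{1+\eta}]\cup[X^{3/2-\eta},O(X^{3/2})].
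\end{equation}
Thus we may write
\begin{equation}\label{eq:decomp}
\Lambda(\Nm\fn)=\Lambda_0(\fn)+L\sum_{i=1}^4(a_i*b_i)(\fn)+\mathcal E(\fn),\qquad
\Lambda_0(\fn)=3L\,1_{\fn\text{ rough}}\sum_{\substack{\fd\mid\fn\\ \Nm\fd\leq X}}\mu(\fd).
\end{equation}
Here $b_1,\dots,b_4$ are the restrictions of $f_1/L$, $1$, $f_2/L$, $f_3$ to rough ideals with norm in $I$. The $a_i$ are the complementary factors, restricted to rough ideals with norm in $J$. All eight functions are $O_\tau(1)$.

We claim that
\begin{equation}\label{eq:E}
\sum_{v\in P}|\mathcal E(\fn(v))|\ll_\tau\eta\,U(P)+\cN.
\end{equation}
Certainly $\mathcal E\ll_\tau L$. There are $O(X^2z_0^{-1/3})$ points with $|F(v)|<X^3/z_0$. There are $O(X^{3/2+\ve})$ for which $|F(v)|$ is a proper prime power, since an ideal has $O(L^2)$ generators of size $O(X)$. At all other points $\mathcal E$ vanishes unless $\fn(v)$ is rough, and it is $O_\tau(\sqrt L)$ unless there is a divisor with norm in \eqref{eq:window}. The claim now follows from Lemma \ref{l:sieve}, \eqref{eq:U} and \eqref{eq:mertens}.

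Let $(a,b)$ be one of the pairs $(a_i,b_i)$. The next two results allow us to replace $b$ by a simpler function. Their implied constants may depend on $\tau$ and $\eta$.

\begin{lem}\label{l:model}
There is a function $h\ll L^{-1}$ supported on $I$, satisfying $h(s)-h(s')\ll L^{-3/2}$ for $s,s'\in I$ with $|\log(s/s')|\leq2\sqrt L$, such that
$$
b^\flat(\fb)=b(\fb)-h(\Nm\fb)\Lambda^\sharp(\Nm\fb)
$$
has the following property. Fix a fractional ideal $\fc\cong\ZZ^3$ and $k\geq1$. If $X^{1/3}\leq B\leq X^{1/2}$, then the sum of $b^\flat(\beta\fc^{-1})$ over the non-zero $\beta\in\fc$ in any cube contained in $[-B,B]^3$, and in any class modulo $q\leq L^k$, is $O(B^3L^{-k})$.
\end{lem}

\begin{lem}\label{l:major}
For every cell $P$ we have $\sum_{v\in P}(a*b^\flat)(\fn(v))=\cN$.
\end{lem}

Let us deduce \eqref{eq:special}, postponing the proofs. Lemma \ref{l:sieve} with $y=z$ and $E=X^{1/100}$ gives
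$$
\sum_{v\in P}\Lambda_0(\fn(v))=\big(\kappa_0+O(\tau^{-4}e^{-1/(100\tau)})\big)U(P)+\cN,\qquad
\kappa_0=\frac{3e^{-\gamma}}\tau\sum_{\substack{\fd\text{ rough}\\ \Nm\fd\leq X}}\frac{\mu(\fd)}{\Nm\fd}.
$$
By Lemma \ref{l:major}, the contribution of $L(a*b)$ is
$$
L\sum_\fa a(\fa)\sum_{\substack{v\in P\\ \fa\mid\fn(v)}}h\Big(\frac{|F(v)|}{\Nm\fa}\Big)\Lambda^\sharp(F(v))+\cN.
$$
Points with $|F(v)|<X^3/z_0$ contribute $\cN$. At the others we replace $|F(v)|$ by $X^3$. This changes $h$ by $O(L^{-3/2})$, unless $\log\Nm\fa$ lies in one of two intervals of length $O(\sqrt L)$, when the change is $O(L^{-1})$. Apply Lemma \ref{l:sieve} with $y=z_0$, $E=X^{\eta/100}$ and $Q=X^{2-\eta/2}$. In view of \eqref{eq:mertens} the contribution is
$$
(\kappa_i+o(1))U(P)+\cN,\qquad \kappa_i=L\sum_\fa\frac{a(\fa)}{\Nm\fa}\,h\Big(\frac{X^3}{\Nm\fa}\Big).
$$
Given $\ve>0$, we may therefore choose $\tau$ and then $\eta$ so that
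\begin{equation}\label{eq:kappa}
\sum_{v\in P}\Lambda(F(v))=(\kappa+O(\ve))U(P)+\cN,\qquad\kappa=\kappa_0+\dots+\kappa_4.
\end{equation}

To evaluate $\kappa$, repeat the argument with the $\fn(v)$ replaced by all ideals with norm in $(X^3/2,X^3]$. Weber's formula for the number of ideals of bounded norm supplies Lemma \ref{l:sieve}, with $\rho(\fa)=1/\Nm\fa$, with remainders saving a power of $X$, and with $U\sim X^3/2$. Lemma \ref{l:major} is replaced by the bound $\sum_{\Nm\fb\leq s}b^\flat(\fb)\ll sL^{-k}$, which the proof of Lemma \ref{l:model} gives on using the prime ideal theorem in place of \eqref{eq:mitsui}. We obtain \eqref{eq:kappa} with the same $\kappa$, and the prime ideal theorem forces $\kappa=1+O(\ve)$. Together with \eqref{eq:U}, this proves \eqref{eq:special}.

\begin{proof}[Proof of Lemma \ref{l:model}]
We use Mitsui's theorem \cite{Mit}, for which see also \cite{KaiM}. Let $X^{\tau/4}\leq Z\leq X$ and $q\leq L^k$, and let $\Omega\subset K\otimes\RR$ be a convex set whose elements have size $O(Z)$. Then
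\begin{equation}\label{eq:mitsui}
\sum_{\substack{0\neq\beta\in\fc\cap\Omega\\ \beta\equiv\beta_0\ (\mathrm{mod}\ q\fc)}}\Lambda_K(\beta\fc^{-1})
=\frac{1_{(\beta_0\fc^{-1},q)=1}\vol(\Omega)}{\varrho_K\varphi_K(q)\operatorname{covol}(\fc)}+O(Z^3L^{-k}),
\end{equation}
where $\varrho_K$ is the residue of $\zeta_K$ at $1$. The same formula holds with $\Lambda^\sharp\circ\Nm$ in place of $\Lambda_K$. This follows from the fundamental lemma, because the prime ideal theorem gives
$\prod_{p<z_0}(1-1/p)^{-1}\prod_{\fp\mid p}(1-1/\Nm\fp)=\varrho_K^{-1}+O(L^{-k})$.

We may alter $b$ on ideals divisible by $\fp^2$, or by a prime $\fp$ of degree at least $2$, with $\Nm\fp\geq z$. Only $O(B^3L^2z^{-1/2})$ values of $\beta$ are affected. Thus we may suppose that, for $\Nm\fb\in I$,
$$
b(\fb)=\sum_{l\leq2/\tau}\frac1{l!}\sum_{\substack{\fp_1\cdots\fp_l=\fb\\ \Nm\fp_i\geq z}}\phi_l(u_1,\dots,u_l),\qquad u_i=\frac{\log\Nm\fp_i}L.
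$$
Here $\phi_l$ is bounded, and is affine on each of the regions cut out by the hyperplanes on which a proper subsum of the $u_i$ equals $1$. For $s\in I$ define
$$
h(s)=\sum_{l\leq2/\tau}\frac1{l!}\sum_{\substack{\fp_2,\dots,\fp_l\\ \Nm\fp_i\geq z}}\frac{\phi_l(u_1,\dots,u_l)1_{u_1\geq\tau}}{u_1L\,\Nm\fg},
$$
where $\fg=\fp_2\cdots\fp_l$ and now $u_1=L^{-1}\log(s/\Nm\fg)$. Clearly $h\ll L^{-1}$. When $\log s$ moves by $O(\sqrt L)$, a summand changes by $O(L^{-3/2}/\Nm\fg)$ unless a discontinuity is crossed. In that case a non-empty subsum of $u_2,\dots,u_l$ lies within $O(L^{-1/2})$ of a prescribed value, and the sum of $1/\Nm\fg$ over such tuples is $O(L^{-1/2})$. This gives the stated continuity.

Now dissect the cube into cubes of side about $BL^{-4k'}$, where $k'$ is large in terms of $k$. Fix $\fp_2,\dots,\fp_l$. Discard the small cubes which meet the set $|\Nm(\beta)|\leq B^3L^{-k'}$, or a discontinuity of the summand with $s=\Nm(\beta\fc^{-1})$. They have total volume $O(B^3L^{-k'/4})$, and on each of the others $\phi_l1_{u_1\geq\tau}1_{s\in I}/u_1$ is constant to within $O(L^{-k'})$. Write $\fg=\beta_*\fc_1^{-1}$, with $\fc_1$ from a fixed finite set and all conjugates of $\beta_*$ of order $\Nm\fg^{1/3}$. Apply \eqref{eq:mitsui} to $\beta/\beta_*$, with $Z=B/\Nm\fg^{1/3}$. We may assume $Z\gg z^{1/3}$, and $\fg$ is coprime to $q$. On summing over $\fp_2,\dots,\fp_l$, we find that the sum of $b(\beta\fc^{-1})$ is
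$$
\frac{1_{(\beta_0\fc^{-1},q)=1}}{\varrho_K\varphi_K(q)\operatorname{covol}(\fc)}\int h\Big(\frac{|\Nm(x)|}{\Nm\fc}\Big)dx+O(B^3L^{-k}),
$$
the integral being over the original cube. The same dissection, with the analogue of \eqref{eq:mitsui} for $\Lambda^\sharp$, gives this expression for the sum of $h\Lambda^\sharp$.
\end{proof}

It remains to prove Lemma \ref{l:major}. We set up the argument so that it also serves in \S\ref{s:general}. Let $b$ now be any function on ideals with $|b|\leq1$. Let $c:\QQ^2\to\mathbb C$ be supported on $\ZZ^2\cap[-X,X]^2$, with $|c|\leq1$. For $1\leq A^3\leq X^{2-\eta/2}$ put
$$
\Sigma(A)=\sum_{A^3/2<\Nm\fa\leq A^3}\Big|\sum_{\substack{v\neq0\\ \fa\mid\fn(v)}}b\big(\fn(v)\fa^{-1}\big)c(v)\Big|.
$$
Let $L\leq M\leq L^{O(1)}$, and set
$$
B=C_FX/A,\qquad S=M^3A^{1/2},\qquad R=M^3BA^{-1/2},
$$
for a large constant $C_F$. Note that
\begin{equation}\label{eq:sizes}
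RS=M^6B,\quad S^3R=C_FM^{12}X,\quad R\geq X^{\eta/4},\quad\text{and}\quad S/R\geq X^{\eta/4}\text{ if }A^3\in J.
\end{equation}
Exponents $O(1)$ attached to $M$ will never depend on $\tau$, $\eta$ or $D$. For $\beta\in\fc$ we abbreviate $b(\beta\fc^{-1})1_{0<|\beta|\leq B}$ to $b(\beta)$, except that we take $b(\beta)=1$ for all $\beta$ when $b$ is identically $1$.

\begin{lem}\label{l:param}
Suppose that $\Sigma(A)\geq X^2/M$ and $X$ is large. Then there is a fractional ideal $\fc\cong\ZZ^3$ from a fixed finite set, and a bilinear map $\Psi:\QQ^3\times\QQ^3\to\QQ^2$, such that
\begin{equation}\label{eq:param}
\EE_{|\beta_1|,|\beta_2|\leq S}\,1_{\beta_1\times\beta_2\neq0}\,
\big|\EE_{|i|,|j|\leq R}\,b(i\beta_1+j\beta_2)\,c\big(\Psi(\beta_1\times\beta_2,i\beta_1+j\beta_2)\big)\big|\geq M^{-O(1)}.
\end{equation}
The coefficients of $\Psi$ are $O(M^2)$ and have bounded denominators. For each $\alpha\neq0$, the map $\Psi(\alpha,\cdot)$ takes the plane $\alpha^\perp$ onto $\QQ^2$.
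\end{lem}

\begin{proof}
Write $\fa\fj=\alpha\fc$, with $\fc$ from a fixed set of class representatives and all conjugates of $\alpha$ of order $A$. We may restrict to one $\fc$. Then $\fa\mid\fn(v)$ precisely when $x-\theta y=\alpha\beta$ with $\beta\in\fc$, in which case $\fn(v)\fa^{-1}=\beta\fc^{-1}$ and $|\beta|\leq B$.

Let $\ell:K\to\QQ$ be linear, with kernel $\QQ+\QQ\theta$ and $\ell(\fj)=\ZZ$. We identify $\alpha$ with the linear form $\beta\mapsto\ell(\alpha\beta)$ on $\fc$. This is an integer vector of order $A$, and $\alpha\beta\in\QQ+\QQ\theta$ if and only if $\alpha\cdot\beta=0$. Let $\Psi_0(\alpha,\beta)$ be the image of $\alpha\beta$ under a fixed linear map $K\to\QQ^2$ sending $x-\theta y$ to $(x,y)$. Since $K$ is a field, $\Psi_0(\alpha,\cdot)$ takes $\alpha^\perp$ onto $\QQ^2$. The inner sum in $\Sigma(A)$ is the sum of $b(\beta)c(\Psi_0(\alpha,\beta))$ over non-zero $\beta\in\alpha^\perp\cap\ZZ^3$.

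The number of orthogonal pairs of non-zero integer vectors, of sizes at most $Z_1$ and $Z_2$, is $O(Z_1^2Z_2^2)$. To see this suppose that $Z_2\leq Z_1$, and write the second vector as $e\beta$ with $\beta$ primitive. The lattice orthogonal to $\beta$ has determinant of order $|\beta|$, and so has $O(Z_1^2/|\beta|)$ points of size at most $Z_1$. Now sum over $\beta$ and $e$.

Let $H=M^2$ and write $\alpha=e\alpha^*$, with $\alpha^*$ primitive. By the last paragraph, the $\alpha$ with $e>H$ contribute $O(X^2/H)$ to $\Sigma(A)$. There are $O(A^2\lambda^2)$ vectors $\alpha$ for which the shortest vector of $\alpha^\perp\cap\ZZ^3$ has order $\lambda$. When $e\leq H$, each gives $O(HB^2/A+B/\lambda)$ values of $\beta$. As $B\geq A^{1/2}$, the range $\lambda\leq A^{1/2}/H$ also contributes $O(X^2/H)$.

For the remaining $\alpha$, a reduced basis of $\alpha^\perp\cap\ZZ^3$ satisfies $|\beta_1|,|\beta_2|\ll HA^{1/2}$, and we may take $\beta_1\times\beta_2=\alpha^*$. Every $\beta$ that occurs is $i\beta_1+j\beta_2$ with $i,j\ll HBA^{-1/2}$. Including $\beta=0$ costs $O(A^3)$. Choose the value of $e\leq H$ that contributes most, put $\Psi=e\Psi_0$, and extend the sum over $\beta_1,\beta_2$ by positivity. Since $S^6R^2\ll M^{24}X^2$, we obtain \eqref{eq:param}.
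\end{proof}

Cauchy's inequality turns \eqref{eq:param} into
\begin{equation}\label{eq:CS}
\big|\EE\,b(\bp)\overline{b(\bp')}\,c(u)\overline{c(u')}\big|\geq M^{-C_1},
\end{equation}
for an absolute constant $C_1$. The average is over $|\beta_1|,|\beta_2|\leq S$ and $|i|,|j|,|i'|,|j'|\leq R$, and
$$
\bp=i\beta_1+j\beta_2,\quad \bp'=i'\beta_1+j'\beta_2,\quad
u=\Psi(\beta_1\times\beta_2,\bp),\quad u'=\Psi(\beta_1\times\beta_2,\bp').
$$
Let $\Delta=ij'-i'j$, so that $\bp\times\bp'=\Delta\,\beta_1\times\beta_2$. For $\delta,\delta'\in\ZZ^3$, the shift
\begin{equation}\label{eq:shift}
(\beta_1,\beta_2)\mapsto(\beta_1+j'\delta+j\delta',\ \beta_2-i'\delta-i\delta')
\end{equation}
sends $\bp$ to $\bp+\Delta\delta$ and $\bp'$ to $\bp'-\Delta\delta'$. Put $Y=S/(RM^{C_2})$, where $C_2$ is a sufficiently large absolute constant. If $|\delta|,|\delta'|\leq Y$, the shift changes the average in \eqref{eq:CS} by $O(M^{-C_2})$. When $A^3\in J$, \eqref{eq:sizes} shows that $Y\geq X^{\eta/5}$.

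A \emph{weight} is a function $\omega(v)=1_{v\equiv v_0\ (\mathrm{mod}\ q)}\phi(v/X)$ on $\ZZ^2$, where $q\leq M$ and $\phi:\RR^2\to[0,1]$ is supported in $[-1,1]^2$ with Lipschitz constant at most $M$. Away from the origin, the characteristic function of a cell with modulus at most $M$ is minorised by a weight that differs from it at $O(X^2/M)$ points.

\begin{proof}[Proof of Lemma \ref{l:major}]
Suppose that the sum exceeds $X^2L^{-k}$ in modulus, with $k\geq D$, and take $M=L^{k+3}$. Both $b^\flat$ and $a*b^\flat$ are $O_\tau(1)$. We replace $P$ by a weight $\omega$ and split $J$ dyadically. This gives $\Sigma(A)\geq X^2/M$ for some $A^3\in J$, with $c=\omega$ and with $b$ a constant multiple of $b^\flat$. Hence \eqref{eq:CS} holds.

Let $q_1$ be $q$ times the common denominator of $\Psi$. Apply \eqref{eq:shift} with $\delta'=0$, and average over $\delta\in q_1\ZZ^3$ with $|\delta|\leq Y$. The points $u,u'$ move by elements of $q\ZZ^2$ of size $XM^{O(1)-C_2}$, so $\omega(u)\omega(u')$ changes by at most $M^{O(1)-C_2}$. It follows that
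$$
\EE\,\big|\EE_\delta\,b(\bp+\Delta\delta)\big|\geq\tfrac12M^{-C_1}.
$$
We may discard the $(i,j)$ with $\gcd(i,j)>M^{C_1+1}$ or $|(i,j)|<RM^{-C_1-1}$. For any other $(i,j)$, each value of $\bp$ arises from at most $M^{O(1)}(S/R)^3$ pairs $(\beta_1,\beta_2)$, and each value of $\Delta$ from at most $M^{O(1)}$ pairs $(i',j')$. Cauchy's inequality and \eqref{eq:sizes} now give
$$
\sum_{\bp\in\ZZ^3}\EE_{|\Delta|\leq2R^2}\big|\EE_\delta\,b(\bp+\Delta\delta)\big|^2\geq B^3M^{-O(1)}.
$$
By Parseval's identity the left side is
$$
\int_{[0,1]^3}|\widehat b(\xi)|^2m(\xi)\,d\xi,\qquad
m(\xi)=\EE_\Delta|\EE_\delta\,e(\Delta\delta\cdot\xi)|^2,
$$
where $\widehat b(\xi)=\sum_\beta b(\beta)e(-\beta\cdot\xi)$. As $\int|\widehat b|^2\ll B^3$, we may restrict to $m(\xi)\geq M^{-O(1)}$.

For such $\xi$, each coordinate satisfies $\|q_1\Delta\xi_l\|\leq M^{O(1)}/Y$ for at least $R^2M^{-O(1)}$ values of $\Delta$. By Vinogradov's lemma \cite[Lemma 3.2]{GT2} there is an integer $1\leq r\leq M^{O(1)}$ with
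$$
\|r\xi_l\|\leq M^{O(1)}/(YR^2)\leq M^{O(1)}/B\qquad(l=1,2,3).
$$
These $\xi$ form a set of measure at most $M^{O(1)}B^{-3}$, so one of them has $|\widehat b(\xi)|\geq B^3M^{-O(1)}$. But $e(\beta\cdot\xi)$ is essentially constant when $\beta$ lies in a fixed class modulo $r$ and a cube of side $BM^{-C}$, with $C$ large. Lemma \ref{l:model} therefore gives $\widehat b(\xi)\ll B^3L^{-k'}$ for every $k'$, a contradiction.
\end{proof}

\section{Theorem \ref{t:nil}: general case}\label{s:general}

In this section all nilmanifolds have bounded dimension and degree, on which the exponents $O(1)$ may depend. A nilmanifold has \emph{complexity} at most $M$ if it carries an $M$-rational Mal'cev basis adapted to its filtration. We view a horizontal character as a homomorphism $\chi:G\to\RR$ with $\chi(\Gamma)\subseteq\ZZ$. Thus $\chi(g(v))=\sum_\bk t_\bk v^\bk$ is a real polynomial. We call $g$ \emph{$Q$-irrational} if there is no $\chi$ with $0<|\chi|\leq Q$ such that $\|t_\bk\|\leq QX^{-\deg\bk}$ for all $\bk\neq0$, where $\deg\bk=k_1+k_2$.

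\begin{lem}\label{l:minor}
There is a constant $C_0$, depending only on the dimension and degree, with the following property. Let $L\leq M\leq L^D$, let $G/\Gamma$ have complexity at most $M$, and let $g$ be $M^{C_0}$-irrational. Let $\Phi$ have mean zero and Lipschitz norm at most $M$, with $|\Phi|\leq1$. Put $c(v)=\omega(v)\Phi(g(v)\Gamma)$, for a weight $\omega$. Then $\Sigma(A)\leq X^2/M$ for large $X$, in each of the cases
\begin{itemize}
\item[(i)] $A^3\leq X^{3/2}$ and $b$ is identically $1$;
\item[(ii)] $A^3\in J$ and $b$ is any function with $|b|\leq1$.
\end{itemize}
\end{lem}

We first explain how Theorem \ref{t:nil} follows. We need the factorisation theorem of Green and Tao, in the form in which it is applied in \cite[\S2]{GT3}.

\begin{lem}\label{l:factor}
In the setting of Theorem \ref{t:nil} there is a constant $D$ such that the following holds. For each $g$ there is an $M\in[L^6,L^D]$ and a partition of $P\setminus\{0\}$ into at most $M^{1/2}$ cells with moduli at most $M$, on each of which
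$$
\Phi(g(v)\Gamma)=c_0+c_1\Phi'(g'(v)\Gamma')+O(L^{-2}).
$$
Here $c_0,c_1\ll1$, and $G'/\Gamma'$, $g'$, $\Phi'$ satisfy the hypotheses of Lemma \ref{l:minor}. All of these may depend on the cell.
\end{lem}

\begin{proof}
Let $C$ be large. By \cite[Theorem 10.2]{GT2} there is an $M_1\in[L,L^{O_C(1)}]$ and a factorisation $g=g_0g_1g_2$ on $[-X,X]^2$. Here $g_0$ is $(M_1,X)$-smooth, $g_2$ is $M_1$-rational, and $g_1$ is totally $M_1^{-C}$-equidistributed in the nilmanifold of an $M_1$-rational subgroup $G_1$.

Partition $P\setminus\{0\}$ into $M_1^{O(1)}$ cells, on each of which $g_2(v)\Gamma=y\Gamma$ is constant and $g_0(v)$ is within $L^{-2}$ of a constant $x$. We may take $y$ to be $M_1^{O(1)}$-rational with bounded coordinates. Put $G'=y^{-1}G_1y$, $\Gamma'=G'\cap\Gamma$ and $g'=y^{-1}g_1y$. Write the function $s\mapsto\Phi(xys\Gamma)$ on $G'/\Gamma'$ as $c_0+c_1\Phi'$, where $c_0$ is its mean. The complexity of $G'/\Gamma'$ and the Lipschitz norm of $\Phi'$ are $M_1^{O(1)}$, with exponents independent of $C$. These bounds are checked in \cite[\S2 and Appendix B]{GT3}, and do not involve the number of variables. Let $M$ be a sufficiently large power of $M_1$, with exponent independent of $C$.

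If $g'$ were not $M^{C_0}$-irrational, we could conjugate the offending character and clear denominators. This would give a non-trivial horizontal character $\chi$ of $G_1$, of size $M^{O(C_0)}$, with $e(\chi\circ g_1)$ nearly constant on a square of side $XM^{-O(C_0)}$. For large $C$ this contradicts total equidistribution.
\end{proof}

The terms $O(L^{-2})$ in Lemma \ref{l:factor} contribute $O(X^2/L)$ to the sum in Theorem \ref{t:nil}. By \eqref{eq:U}, the sum of $U(P')$ over the cells $P'$ is $O(X^2)$. Hence \eqref{eq:special} shows that the constants $c_0$ contribute $o(X^2)$.

For the remaining term we replace each cell $P'$ by a weight $\omega$ minorising it, at a cost of $O(LX^2/M)$. Put $c(v)=\omega(v)\Phi'(g'(v)\Gamma')$ and insert \eqref{eq:decomp}. The function $\mathcal E$ is handled by \eqref{eq:E}. Each $L(a_i*b_i)$ contributes $O_\tau(L^2X^2/M)$, by Lemma \ref{l:minor}(ii).

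In $\Lambda_0$ we replace the roughness condition by the upper bound sieve $\sum_{e\mid\Nm\fn}\lambda_e$ of level $X^{1/100}$, in which $|\lambda_e|\leq1$. By Lemma \ref{l:sieve} this costs $O(\tau^{-4}e^{-1/(100\tau)}U(P'))+\cN$. For square-free $e$ we have
$$
1_{e\mid\Nm\fn}=\mu(e)\sum_\fe\mu(\fe)1_{\fe\mid\fn},
$$
where $\fe$ runs over the square-free ideals whose norm has the same prime factors as $e$. Thus $\Lambda_0$ has been replaced by a sum over $\fd\fe\mid\fn$, with $\Nm(\fd\fe)\leq X^{1.03}$. The coefficients are $O(L)$, since $\fd\fe$ determines $\fd$ and $\fe$. Lemma \ref{l:minor}(i) bounds the contribution by $O(L^2X^2/M)$. We treat $\Lambda^\sharp$ in the same way, the sieve now costing only $\cN$.

Summing over the cells, we conclude that the sum in Theorem \ref{t:nil} is
$$
\ll\big(\tau^{-4}e^{-1/(100\tau)}+O_\tau(\eta)+o(1)\big)X^2.
$$
The theorem follows on letting $X\to\infty$, then $\eta\to0$, and then $\tau\to0$.

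Our remaining task is Lemma \ref{l:minor}. We use the quantitative Leibman theorem \cite[Theorem 8.6]{GT2}, as corrected in the erratum to that paper (see also \cite{Leng}). It concerns a polynomial orbit on a box with sides $T_1,\dots,T_k\geq M^{O(1)}$, in a nilmanifold of complexity at most $M$. If the orbit is not $M^{-1}$-equidistributed, then some non-trivial horizontal character of size $M^{O(1)}$ takes it to a polynomial whose coefficient of $n^\bj$ is within $M^{O(1)}T^{-\bj}$ of an integer, for all $\bj\neq0$. Here $T^\bj=\prod_iT_i^{j_i}$.

\begin{lem}\label{l:leibman}
Let $c$ be as in Lemma \ref{l:minor}, but with no assumption of irrationality. Let $u_1,\dots,u_l:\QQ^k\to\QQ^2$ be polynomial maps with coefficients of size at most $M$. Suppose that $k$, $l$, the degrees and the denominators are bounded, and that
\begin{itemize}
\item[(a)] the polynomials $u_r^\bk$, for $1\leq r\leq l$ and $\bk\neq0$, are linearly independent;
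\item[(b)] every monomial $n^\bj$ occurring in a $u_r$ has $X/M\leq T^\bj\leq MX$.
\end{itemize}
There is a constant $C_3$ such that, if $X$ is large, all $T_i\geq M^{C_3}$ and
$$
\Big|\EE_{|n_i|\leq T_i}\prod_{r=1}^lc_r(u_r(n))\Big|\geq M^{-1}\qquad(c_r\in\{c,\bar c\}),
$$
then $g$ is not $M^{C_3}$-irrational.
\end{lem}

\begin{proof}
Let $q_1$ be the modulus of $\omega$ times the common denominator. Split the range of $n$ into classes modulo $q_1$ and boxes with sides of order $T_iM^{-6}$. By (b), each $\omega(u_r(n))$ varies by $O(M^{-3})$ on each piece. Choose a piece $\{n_0+q_1m\}$ on which the average is at least $M^{-1}$ in modulus. The weights do not vanish identically there, so the maps $m\mapsto u_r(n_0+q_1m)$ have integer coefficients. Hence $(g(u_r(n_0+q_1m)))_r$ is a polynomial sequence in $G^l$, once the filtration has been dilated by the degree of the $u_r$. Since $\Phi$ has mean zero, the orbit is not $M^{-O(1)}$-equidistributed.

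We obtain horizontal characters $\chi_1,\dots,\chi_l$ of size $M^{O(1)}$, not all trivial, for which
$$
\sum_r\chi_r\big(g(u_r(n))\big)=\sum_{r,\bk}t_{r,\bk}\,u_r(n)^\bk
$$
satisfies the conclusion of the Leibman theorem as a polynomial in $m$. Substitute $m=(n-n_0)/q_1$, and multiply the $\chi_r$ by a bounded power of $q_1$. As the $i$th coordinate of $n_0$ is $O(T_i)$, the coefficient of each $n^\bj$ with $\bj\neq0$ is then within $M^{O(1)}T^{-\bj}$ of an integer.

By (b), the monomials in $u_r^\bk$ have $T^\bj=X^{\deg\bk}M^{O(1)}$. Terms with different values of $\deg\bk$ therefore share no monomial. Fix $s\geq1$, and consider the matrix that takes $(t_{r,\bk})_{\deg\bk=s}$ to the corresponding coefficients. Its entries are at most $M^{O(1)}$ and have bounded denominators, and its columns are independent by (a). Cramer's rule gives an integer $1\leq Q_s\leq M^{O(1)}$ such that $\|Q_st_{r,\bk}\|\leq M^{O(1)}X^{-s}$ whenever $\deg\bk=s$. Multiplying a non-trivial $\chi_r$ by $\prod_sQ_s$ completes the proof.
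\end{proof}

\begin{proof}[Proof of Lemma \ref{l:minor}]
Suppose that $\Sigma(A)>X^2/M$, so that \eqref{eq:param} and \eqref{eq:CS} hold. We apply Lemma \ref{l:leibman}, with $M$ replaced by a bounded power of itself. This gives a contradiction if $C_0$ is large enough.

In case (i), assume first that $S\geq M^C$ for a large constant $C$. We use the maps $u,u'$ in \eqref{eq:CS}. Condition (b) follows from \eqref{eq:sizes}. Each map has Zariski dense image by Lemma \ref{l:param}, so its two coordinates are algebraically independent. Moreover $u^\bk$ is homogeneous of positive degree in $i,j$ and free of $i',j'$, while the reverse holds for $(u')^\bk$. This gives (a).

If instead $S<M^C$, we fix independent vectors $\beta_1,\beta_2$ for which the inner average in \eqref{eq:param} is at least $M^{-O(1)}$. Then $u$ is an invertible linear function of $(i,j)$ with coefficients at most $M^{O(1)}$, and $R=XM^{O(1)}$. Lemma \ref{l:leibman} applies with $l=1$.

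In case (ii) we apply \eqref{eq:shift} to \eqref{eq:CS} and average over $|\delta|,|\delta'|\leq Y$. The coefficient $b(\bp+\Delta\delta)$ is independent of $\delta'$, and $b(\bp'-\Delta\delta')$ is independent of $\delta$. Two applications of Cauchy's inequality remove them both, and leave
$$
\EE\ \EE_{\delta_0,\delta_1,\delta_0',\delta_1'}\prod_{r,s\in\{0,1\}}\mathcal C^{r+s}\Big(c(u_{rs})\overline{c(u'_{rs})}\Big)\geq M^{-O(1)}.
$$
Here $\mathcal C$ denotes complex conjugation, and $u_{rs},u'_{rs}$ are the results of applying \eqref{eq:shift} to $u,u'$ with $(\delta,\delta')=(\delta_r,\delta'_s)$. These eight maps are polynomials in all the variables. The ranges $S,R,Y$ exceed a fixed power of $X$. Since $RY=SM^{-C_2}$, condition (b) again follows from \eqref{eq:sizes}.

To check (a), work over the field of rational functions in $\beta_1,\beta_2,i,j,i',j'$. Over this field the four vectors
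$$
\bp_r=\bp+\Delta\delta_r,\qquad \bp'_s=\bp'-\Delta\delta'_s
$$
are independent variables, and
$$
u_{rs}=\Delta^{-1}\Psi(\bp_r\times\bp'_s,\bp_r),\qquad
u'_{rs}=\Delta^{-1}\Psi(\bp_r\times\bp'_s,\bp'_s).
$$
If $\deg\bk=k\geq1$, then $u_{rs}^\bk$ has bidegree $(2k,k)$ in $(\bp_r,\bp'_s)$, and $(u'_{rs})^\bk$ has bidegree $(k,2k)$. Neither involves the other two vectors. So monomials in different maps have different multidegrees, and it suffices to treat one map at a time. Given $\alpha\neq0$ and a non-zero $\bp_r\in\alpha^\perp$, there is a $\bp'_s$ with $\bp_r\times\bp'_s=\alpha$. By Lemma \ref{l:param}, $u_{rs}$ therefore has Zariski dense image, and so does $u'_{rs}$ by symmetry. This proves (a), and with it the lemma.
\end{proof}

\section{Treatment of $T(N)$}\label{s:T}

We now prove Theorem \ref{t:main}. For large $p$, transversality makes the events $p\mid F_j(\psi_jn+a_j)$ pairwise independent. Hence
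\begin{equation}\label{eq:local}
\sigma_p=\big(1+O(p^{-2})\big)\prod_j\frac{1-n_{j,p}/p}{1-1/p},
\end{equation}
where $n_{j,p}$ counts the prime ideals of norm $p$ in the field attached to $F_j$. By the prime ideal theorem the product of these factors converges to a non-zero limit, uniformly in the $a_j$.

Let $\Lambda'(n)$ be $\Lambda(n)$ if $|n|$ is a prime exceeding $N^{1/2}$, and $0$ otherwise. We have $\Lambda'(F_j(v))=\Lambda(F_j(v))$ for all but $O(N^{3/2+\ve})$ vectors $v\ll N$. So we may use $\Lambda'$ both in $T(N)$ and in Theorem \ref{t:nil}, where $X$ will be a large constant multiple of $N$.

Let $W=\prod_{p\leq w}p$ and $N'=N/W$. In this section $o(1)$ refers to the limit in which $N\to\infty$ and then $w\to\infty$. Write $n=Wm+s$, with $s\in[0,W)^d$, so that
$$
\psi_jn+a_j=W(\psi_jm+c_j)+b_j,\qquad b_j\in[0,W)^2,\quad c_j\ll N'.
$$
Only those $s$ contribute for which every $F_j(b_j)$ is coprime to $W$, and their number is $W^d(\varphi(W)/W)^t\prod_{p\leq w}\sigma_p$. In particular we may assume that no $F_j$ has a fixed prime divisor. It now suffices to prove that, uniformly in these $s$,
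\begin{equation}\label{eq:goal}
\sum_{m\in\ZZ^d\cap\cR'}\prod_jf_j(\psi_jm+c_j)=\vol(\cR')+o(N'^d),
\end{equation}
where $\cR'=W^{-1}(\cR-s)$ and
$$
f_j(v)=\frac{\varphi(W)}W\Lambda'(F_j(Wv+b_j)).
$$
Define $f_j^\sharp$ in the same way, using $\Lambda^\sharp$.

Fix a smooth real function $\vartheta$ supported in $[-1,1]$, with $\vartheta(0)>0$ and $\int_0^\infty\vartheta'^2=1$. Let $R_0$ be a sufficiently small fixed power of $N$, and put
$$
\nu_j(v)=\frac{\varphi(W)}W\log R_0\,\Big(\sum_{e\mid F_j(Wv+b_j)}\mu(e)\vartheta\Big(\frac{\log e}{\log R_0}\Big)\Big)^2.
$$
Then $0\leq f_j\ll\nu_j$. We need the following analogue of the linear forms estimate in \cite[Appendix D]{GT1}.

\begin{lem}\label{l:forms}
Let $\phi_1,\dots,\phi_k:\ZZ^r\to\ZZ^2$ be a fixed transversal system, and let $j_1,\dots,j_k\leq t$. Suppose that $\log R_0/\log N$ is small in terms of $k$ and $r$. Then
$$
\sum_{m\in\ZZ^r\cap\Omega}\prod_{i=1}^k\nu_{j_i}(\phi_im+d_i)=\vol(\Omega)+o(N'^r),
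$$
uniformly in $d_i\in\ZZ^2$ and in convex sets $\Omega$ of diameter $O(N')$. The same holds with every $\nu_j$ replaced by $f_j^\sharp$.
\end{lem}

\begin{proof}
The second statement follows from the fundamental lemma and \eqref{eq:local}, applied to the $\phi_i$ and to $w<p<z_0$. For the first, expand the squares and count points in residue classes, with error $O(N'^{r-1}R_0^{O_{k,r}(1)})$. Write $e^x\vartheta(x)=\int\Theta(\xi)e^{-\mathrm ix\xi}d\xi$, where $\Theta$ decays rapidly. Put $s_i=(1+\mathrm i\xi_i)/\log R_0$, and define $s_i'$ similarly. The main term is
$$
\vol(\Omega)\Big(\frac{\varphi(W)}W\log R_0\Big)^k\int\prod_{p>w}E_p\ \prod_i\Theta(\xi_i)\Theta(\xi_i')\,d\xi_i\,d\xi_i'.
$$
Here pairwise independence gives
$$
E_p=1-\sum_i\frac{n_{j_i,p}}p\big(p^{-s_i}+p^{-s_i'}-p^{-s_i-s_i'}\big)+O(p^{-2}).
$$
The Euler product is at most $(\log R_0)^{O(k)}$, so we may restrict to $|\xi_i|,|\xi_i'|\leq(\log R_0)^{1/2}$. Let $\zeta_i$ be the Dedekind zeta function attached to $F_{j_i}$, without its factors above $p\leq w$. For the arguments that occur, $\zeta_i(1+s)=(1+o(1))\varphi(W)/(Ws)$. Hence
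$$
\prod_{p>w}E_p=(1+o(1))\prod_i\frac{\zeta_i(1+s_i+s_i')}{\zeta_i(1+s_i)\zeta_i(1+s_i')}
=(1+o(1))\prod_i\frac W{\varphi(W)}\frac{s_is_i'}{s_i+s_i'}.
$$
The lemma follows from the identity
$$
\iint\frac{(1+\mathrm i\xi)(1+\mathrm i\xi')}{2+\mathrm i\xi+\mathrm i\xi'}\Theta(\xi)\Theta(\xi')\,d\xi\,d\xi'=\int_0^\infty\vartheta'^2=1.\qedhere
$$
\end{proof}

For a real function $f$ of finite support on $\ZZ^2$, define the Gowers norm $\|f\|_k$ by
$$
\|f\|_k^{2^k}=N'^{-2k-2}\sum_{v,h_1,\dots,h_k\in\ZZ^2}\ \prod_{\epsilon\in\{0,1\}^k}f(v+\epsilon_1h_1+\dots+\epsilon_kh_k).
$$

\begin{lem}\label{l:gowers}
Fix $k\geq2$. For any square $\mathcal B$ with side of order $N'$, lying within $O(N')$ of the origin, we have $\|(f_j-1)1_{\mathcal B}\|_k=o(1)$.
\end{lem}

\begin{proof}
The maps $v+\epsilon_1h_1+\dots+\epsilon_kh_k$ are transversal. On expanding and using Lemma \ref{l:forms}, we see that $(\nu_j-1)1_{\mathcal B}$ and $(f_j^\sharp-1)1_{\mathcal B}$ have norm $o(1)$ for the orders $k$ and $2k$. It remains to treat $f=(f_j-f_j^\sharp)1_{\mathcal B}$, which is $O(\nu)$ for $\nu=(\nu_j+f_j^\sharp)/2$.

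We use the inverse theorem of \cite{GTZ}, in the relative form due to Dodos and Kanellopoulos \cite[Theorem 5.1]{DK}. For each $\delta>0$ it provides $\delta_1,\delta_2>0$ and finitely many nilmanifolds with the following property. Let $Z'\in[20Z,40Z]$ be prime, and let $\nu\geq0$ satisfy $\|\nu-1\|_{U^{2k}(\ZZ/Z'\ZZ)}\leq\delta_1$. If $|f|\leq\nu$ on $[1,Z]$ and $\|f\|_{U^k[Z]}\geq\delta$, then $|\EE_{n\leq Z}f(n)\Phi(g^nx_0)|\geq\delta_2$. Here $x_0$ lies in one of the nilmanifolds $G/\Gamma$, $g\in G$, and $\Phi$ has Lipschitz norm $O_\delta(1)$.

Let $Q$ be an integer close to ten times the side of $\mathcal B$. A translate of the map $(x,y)\mapsto x+Qy$ embeds $\mathcal B\cap\ZZ^2$ in $[1,Z]$, with $Z$ of order $N'^2$. This is a Freiman isomorphism onto its image, so it preserves the sums defining the Gowers norms. Extend $f$ by $0$ and $\nu$ by $1$, and rescale $f$ so that $|f|\leq\nu$.

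If the lemma failed, we could fix a large $w$ and a class $b_j$ for which $f$ correlates with $\Phi(g^{x+Qy}x_0)$ for arbitrarily large $N$. Since $g$ has real powers in $G$, this is a polynomial nilsequence in the variable $Wv+b_j$. That contradicts Theorem \ref{t:nil}.
\end{proof}

We finish with a generalised von Neumann argument, as in \cite[Appendix C]{GT1}. Let $N_1$ be a prime of order $N'$, so large that $\cR'$ and the sets $\psi_j\cR'+c_j$ lie within $N_1/4$ of the origin. We regard $f_j$ and $\nu_j$ as functions on $\mathcal G=(\ZZ/N_1\ZZ)^2$, using the least residues in absolute value. Lemma \ref{l:forms} remains true for averages modulo $N_1$, as we see by cutting the range into $O(1)$ convex pieces. Cutting $\mathcal G$ into sixteen squares, we deduce from Lemma \ref{l:gowers} that $\|f_j-1\|_{U^k(\mathcal G)}=o(1)$.

Put $\tilde\nu_j=(1+\nu_j)/2$. We approximate $1_{\cR'}$ from inside by a Lipschitz function of $m/N_1$, and then approximate that uniformly by a trigonometric polynomial. By Lemma \ref{l:forms} the resulting error in \eqref{eq:goal} can be made at most $(\ve+o(1))N'^d$, using $O_\ve(1)$ frequencies. We also write $\prod_jf_j-1=\sum_j(f_j-1)\prod_{i>j}f_i$. After relabelling, it suffices to show that
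$$
\mathcal A=\EE_{m\in(\ZZ/N_1\ZZ)^d}\,e(\xi\cdot m/N_1)\prod_jh_j(\psi_jm+c_j)=o(1),
$$
where $\xi\in\ZZ^d$, $h_1=f_1-1$ and $|h_j|\ll\tilde\nu_j$ for all $j$. We may assume that $t\geq3$, by adjoining new pairs of variables for which $h_j=\tilde\nu_j=1$.

By transversality, $\psi_j$ has rank $2$ on $\ker\psi_i$ whenever $j\neq i$. A generic plane in $\ker\psi_i$ therefore gives a linear map $\pi_i:\ZZ^2\to\ker\psi_i$ such that $\psi_j\pi_i$ is non-singular for all $j\neq i$. Replace $m$ by $m+\pi_2y_2+\dots+\pi_ty_t$, and average over $y_i\in\mathcal G$. For $j\geq2$ the $j$th factor is independent of $y_j$. Since $t\geq3$, the exponential can be shared among these factors without spoiling this property.

We now apply Cauchy's inequality $t-1$ times. The step for $j$ bounds the copies of the $j$th factor by $\tilde\nu_j$, and replaces $y_j$ by two variables $y_j^0,y_j^1$. The distinct arguments of the functions $\tilde\nu_j$ always form a transversal system. For different $j$ this is seen in the variable $m$. For equal $j$ it is seen in a pair $y_i^0,y_i^1$ with $i\neq j$. Hence the averages split off at each step are $O(1)$ by Lemma \ref{l:forms}, and
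$$
|\mathcal A|^{2^{t-1}}\ll\EE\,\mathcal H\mathcal W,\qquad
\mathcal H=\prod_{\epsilon_2,\dots,\epsilon_t\in\{0,1\}}h_1\Big(\psi_1m+c_1+\sum_{i\geq2}\psi_1\pi_iy_i^{\epsilon_i}\Big).
$$
Here $\mathcal W$ is the product, over $j\geq2$, of the $2^{t-2}$ corresponding values of $\tilde\nu_j$.

Each $\psi_1\pi_i$ permutes $\mathcal G$, so $\EE\,\mathcal H=\|h_1\|_{U^{t-1}(\mathcal G)}^{2^{t-1}}=o(1)$. To compare $\EE\,\mathcal H\mathcal W$ with this, replace $m$ by $m+\pi_1y_1$, which leaves $\mathcal H$ unchanged. Let $\mathcal V$ be defined like $\mathcal H$, with $\tilde\nu_1$ in place of $h_1$. Then
$$
|\EE\,\mathcal H(\mathcal W-1)|^2\ll\EE\,\mathcal V\,\big|\EE_{y_1}\mathcal W-1\big|^2.
$$
On expanding the square we meet three more transversal systems, and Lemma \ref{l:forms} shows that the right side is $1-2+1+o(1)$. Thus $\mathcal A=o(1)$. This establishes \eqref{eq:goal}, and Theorem \ref{t:main} is proved.

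\section{Norm equations}\label{s:norm}

Finally we prove Theorem \ref{t:hasse}. Suppose that the system has a real solution with $u=u_\infty$, and a solution over each $\QQ_p$ with $u=u_p$. Let $k$ be the product of the degrees of the $E_j$. After scaling by $k$th powers we may assume that $u_p\in\ZZ_p^d$ and $|u_\infty|<1$. Let $\mathcal S$ be a finite set of primes. We take it to contain those that ramify in some $E_j$, and those for which $\prod_jF_j(\psi_ju)$ vanishes at every point of $\FF_p^d$.

Choose $s\in\ZZ^d$ and a high power $Q$ of $\prod_{p\in\mathcal S}p$ such that $F_j(\psi_ju)/F_j(\psi_ju_p)$ is the $k$th power of a $p$-adic unit whenever $u\equiv s\pmod Q$ and $p\in\mathcal S$. Let $D_j$ be the part of $|F_j(\psi_js)|$ composed of primes in $\mathcal S$. We may suppose that $D_j\mid Q$. In a basis of the lattice $\ZZ\psi_js+Q\ZZ^2$, the form $F_j/D_j$ is then an integral irreducible cubic form $F_j'$. Thus
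$$
F_j(\psi_j(s+Qm))=D_jF_j'(\psi_j'm+a_j),
$$
for a transversal system $\psi_j'$ and fixed $a_j\in\ZZ^2$.

The values $F_j'(\psi'_jm+a_j)$ have no prime factor in $\mathcal S$. By the choice of $\mathcal S$, all the factors $\sigma_p$ for this system are positive. Apply Theorem \ref{t:main}, with $\cR$ the dilate by $N$ of a small cube about $u_\infty$. For large $N$ we obtain a point $u=s+Qm$ at which each $F_j(\psi_ju)$ has the sign of $F_j(\psi_ju_\infty)$, and equals $\pm D_j$ times a power of a prime $p_j$.

This number is a local norm from $E_j$ at infinity and at the primes in $\mathcal S$. At every other prime except $p_j$ it is a unit and $E_j$ is unramified, so it is a local norm there too. As $E_j/\QQ$ is cyclic, the reciprocity law shows that it is also a local norm at $p_j$. By Hasse's norm theorem it is a global norm, which completes the proof of Theorem \ref{t:hasse}.

\end{document}
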